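# Instantons and the Hölder regularity of four-dimensional homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that instanton gauge theory obstructs homeomorphisms which are only Hölder continuous. The manifolds $K3\#\overline{\mathbb{CP}}^2$ and $3\mathbb{CP}^2\#20\overline{\mathbb{CP}}^2$ are homeomorphic, but if a homeomorphism between them and its inverse have Hölder exponents $a$ and $b$, then $ab\le 8/9$. There are similar bounds for the slice discs of a knot with trivial Alexander polynomial, for a cork, and for an exotic $\mathbb R^4$. The proof replaces connections singular along a surface by a holonomy perturbation spread over smooth approximations of the surface. The ambient metric stays smooth, so no elliptic theory with rough coefficients is needed.

**Contents.** 1. Introduction. 2. Background on holonomy perturbations. 3. The perturbation associated to a topological sphere. 4. The vanishing theorem. 5. Applications.

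## 1 Introduction

Freedman's theory [Fr, FQ] and instanton gauge theory [DK] give very different accounts of surfaces in 4-manifolds. In the first, many homology classes are represented by flat spheres, and every knot with trivial Alexander polynomial is slice. In the second, anti-self-dual connections obstruct the existence of such spheres and discs. Connections singular along the surface [KM1] are especially effective. For example, the Chern–Simons filtration of Daemi and Scaduto [DS1, DS2] turns the non-negativity of their energy into constraints on concordances and on double points.

Freedman's maps arise from infinite processes, whereas singular connections require a smooth surface. This raises the question of how irregular Freedman's maps have to be. In dimensions other than four, homeomorphic closed smooth manifolds are bi-Lipschitz equivalent, by Sullivan [Su]. In dimension four, Donaldson and Sullivan [DSu] developed gauge theory for quasiconformal structures, and found homeomorphic manifolds which are not quasiconformally equivalent, hence not bi-Lipschitz equivalent. Their method does not apply to Hölder maps, which need not be differentiable anywhere. We know of no earlier result which excludes a Hölder exponent less than one.

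This paper gives such a result. For a continuous injection $q$ of a compact metric space into a metric space, set
$$\omega_q(r)=\sup\{d(qy,qy'): d(y,y')\le r\},\qquad \omega_{q^{-1}}(r)=\sup\{d(y,y'): d(qy,qy')\le r\},$$
and define the *distortion* of $q$ at scale $\rho$ by
$$D_q(\rho)=\omega_{q^{-1}}(\omega_q(\rho)).\tag{1.1}$$
We call $q$ an *$(a,b)$-Hölder* map if $\omega_q(r)\le Cr^a$ and $\omega_{q^{-1}}(r)\le Cr^b$, where $0<a,b\le1$. In this case $D_q(\rho)\le C'\rho^{ab}$. All smooth manifolds carry Riemannian metrics, whose choice affects only constants.

**Theorem 1.2.** *For every homeomorphism $h:3\mathbb{CP}^2\#20\overline{\mathbb{CP}}^2\to K3\#\overline{\mathbb{CP}}^2$ there is $c>0$ such that*
$$D_h(\rho)\ge c\,\rho^{8/9}$$
*for all sufficiently small $\rho$. In particular, these homeomorphic manifolds admit no $(a,b)$-Hölder homeomorphism with $ab>8/9$.*

For instance, $h$ and $h^{-1}$ cannot both be Hölder of exponent $0.95$, and they cannot both lie in the Sobolev space $W^{1,70}$.

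### Motivation

An instanton singular along a smooth surface $\Sigma$, with holonomy parameter $\alpha$, has energy
$$k+2\alpha l-\alpha^2\,\Sigma\cdot\Sigma,\tag{1.3}$$
where $k$ and $l$ are the instanton and monopole numbers [KM1]. One can think of it as a connection whose curvature has a point mass of size $\alpha$ in each normal plane. We smear this mass over a family of smooth maps of spheres, and use holonomy around circles of latitude to choose its direction in the Lie algebra. This gives a bundle-valued 2-form $P(A)$ and a perturbed equation
$$(F_A+\alpha P(A))^+=0.$$

The energy of a solution is again quadratic in $\alpha$. If the bundle has non-zero $w_2$ on the spheres, the linear term is a non-zero topological constant. The quadratic term is a weighted count of intersections between the spheres. When the spheres approximate the fibres of a topologically embedded $S^2\times D^2$, these intersections cancel algebraically at small scales. For a Hölder embedding, we show that the weights vary slowly enough for the cancellation to survive. The energy is then negative for a suitable $\alpha$, so there is no solution.

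### A vanishing theorem for rough spheres

Let $X$ be a smooth, closed, oriented, simply connected 4-manifold with $b^+(X)\ge2$. Let $E\to X$ be an $SO(3)$-bundle with $w_2(E)\ne0$ whose instanton moduli space has virtual dimension zero. Write $n(X,E)\in\mathbb Z$ for the Donaldson invariant which counts its points. It is classical that $n(X,E)=0$ if $X$ contains a smooth sphere of square zero on which $w_2(E)$ is non-zero. Our main result extends this to spheres of low regularity.

**Theorem 1.4.** *Let $q:S^2\times D^2\to X$ be a continuous injection such that $w_2(E)$ is non-zero on $q(S^2\times 0)$. If $n(X,E)\neq0$, then there is $c>0$ such that $D_q(\rho)\ge c\rho^{8/9}$ for all sufficiently small $\rho$. In particular, if $q$ is $(a,b)$-Hölder with $ab>8/9$, then $n(X,E)=0$.*

### Slice discs, corks and exotic $\mathbb R^4$

Say that a knot $K\subset S^3$ is *$(a,b)$-Hölder slice* if there is an $(a,b)$-Hölder embedding $q:D^2\times D^2\to B^4$, with $q^{-1}(S^3)=\partial D^2\times D^2$, whose restriction to $\partial D^2\times D^2$ smoothly parametrizes a tubular neighborhood of $K$. If the Hölder condition is dropped, such an embedding exists whenever $K$ has trivial Alexander polynomial [FQ].

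**Theorem 1.5.** *There is an untwisted Whitehead double which is not $(a,b)$-Hölder slice for any $a,b$ with $ab>8/9$.*

**Theorem 1.6.**

*(i) There are a smooth compact contractible 4-manifold $C$ and a diffeomorphism of $\partial C$ which extends to a homeomorphism of $C$, but not to an $(a,b)$-Hölder homeomorphism with $ab>8/9$.*

*(ii) There is an open subset $\mathcal R\subset\mathbb R^4$ homeomorphic to $\mathbb R^4$ with the following property. If a homeomorphism $\mathcal R\to\mathbb R^4$ is $(a,b)$-Hölder on each compact set, then $(ab)^2\le8/9$.*

### Further discussion

Holonomy perturbations go back to Donaldson [D] and Floer [Fl], and we use them in the form developed by Kronheimer [K2]. The closest precedent for our argument is [KM2]. There Kronheimer and Mrowka, building on [BD], use a large holonomy perturbation in a smooth product region to empty a moduli space. The scheme of mollifying and then estimating a quadratic error is familiar from the work of Constantin, E and Titi on Onsager's conjecture [CET]. In dimension three, the modulus of continuity forced on a wild homeomorphism was studied by Freedman and Starbird for the Bing involution [FSt].

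Our results do not contain those of [DSu], since a quasiconformal map may have a small Hölder exponent. We do not exclude all Hölder exponents, and we do not claim that $8/9$ is sharp.

**Question 1.7.** Are the manifolds in Theorem 1.2 related by an $(a,b)$-Hölder homeomorphism for some $a,b>0$? If so, what is the supremum of $ab$?

The proof needs a smooth ambient manifold. It therefore leaves open whether every topological 4-manifold has an atlas whose transition maps have Hölder exponent close to one.

*Organization.* Section 2 reviews holonomy perturbations and shows that a non-zero invariant forces approximate solutions for perturbations of any size. The form $P(A)$ is constructed in Section 3. The two terms of the energy are studied in Section 4, where Theorem 1.4 is proved. The remaining theorems are deduced in Section 5.

## 2 Background on holonomy perturbations

In this section we fix conventions and recall the analytical results that we use. Throughout, $X$ and $E$ are as in the paragraph preceding Theorem 1.4. Norms without a subscript are $L^2$ norms.

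### 2.1 Curvature and holonomy

We identify $SU(2)$ with the unit quaternions and $\mathfrak{su}(2)$ with $\operatorname{Im}\mathbb H$, with its standard inner product. Regard $E$ as an oriented Euclidean 3-plane bundle. Then $\mathbb R\oplus E$ is a bundle of quaternion algebras, and the curvature $F_A$ of a connection is an $E$-valued 2-form. For any $E$-valued 2-form $\beta$ and any connection $A$,
$$\int_X\langle\beta\wedge\beta\rangle=\|\beta^+\|^2-\|\beta^-\|^2,\qquad \int_X\langle F_A\wedge F_A\rangle=\pi^2p_1(E).\tag{2.1}$$
In particular,
$$\|F_A\|^2=2\|F_A^+\|^2-\pi^2p_1(E).\tag{2.2}$$

The holonomy around a loop $\ell:\mathbb R/2\pi\mathbb Z\to X$ is conjugation by a unit quaternion, which is defined up to sign. A null-homotopy of $\ell$ fixes the sign: we require the quaternion to vary continuously along the homotopy and to equal $1$ at the constant loop. Two null-homotopies give opposite signs exactly when $w_2(E)$ is non-zero on the sphere that they form. From now on, holonomy means such a quaternion.

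Let $\ell_\tau$ be a smooth family of loops, and let $g(\tau,\sigma)$ be the holonomy of $\ell_\tau$ based at $\ell_\tau(\sigma)$. Then $g$ is parallel in $\sigma$. By the standard variation formula, $(\nabla_\tau g)g^{-1}$ at $\sigma=0$ is, up to a universal sign, the integral over $\sigma$ of $F_A(\partial_\tau\ell,\partial_\sigma\ell)$ transported to the basepoint. Since $\operatorname{Re}(\xi g)=-\langle\xi,\operatorname{Im}g\rangle$ for imaginary $\xi$, we obtain
$$|\nabla_\tau g(\tau,0)|\le\int_0^{2\pi}|F_A(\partial_\tau\ell,\partial_\sigma\ell)|\,d\sigma,\tag{2.3}$$
$$\frac{d}{d\tau}\operatorname{Re}g=\pm\int_0^{2\pi}\langle F_A(\partial_\tau\ell,\partial_\sigma\ell),\operatorname{Im}g(\tau,\sigma)\rangle\,d\sigma,\tag{2.4}$$
again with a universal sign.

### 2.2 Perturbed moduli spaces

For $k\ge0$, let $E_k$ be the bundle with $w_2(E_k)=w_2(E)$ and $p_1(E_k)=p_1(E)+4k$. Its moduli space has virtual dimension
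$$-2p_1(E_k)-3(1+b^+)=-8k.$$
Fix a generic metric on $X$, so that these moduli spaces are regular and contain no reducibles [DK, Chapter 4]. They are empty for $k>0$, and $n(X,E)$ is the signed count of the finite moduli space for $k=0$.

**Definition 2.5.** Let $B\subset X$ be a closed ball. Let $\gamma:S^1\times B\to X$ be a smooth submersion with $\gamma(0,x)=x$, together with a null-homotopy of this family of loops. Let $\eta$ be a smooth self-dual 2-form supported in the interior of $B$. The associated *elementary perturbation* sends a connection $A$ to the $E$-valued form
$$x\longmapsto\eta(x)\otimes\operatorname{Im}\operatorname{hol}_{\gamma(\cdot,x)}(A).\qquad\diamond$$

Choose a countable family $(B_i,\gamma_i)$ such that, for each $x$, the loops $\gamma_i(\cdot,x)$ with $x\in\operatorname{int}B_i$ are $C^1$-dense among loops based at $x$. The family may include any given finite collection. Fix a large Sobolev index $j$. For suitable constants $C_i\ge1$, let $\mathcal W$ be the Banach space of sequences $\eta=(\eta_i)$ of self-dual forms, with $\eta_i$ supported in $B_i$, such that
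$$\|\eta\|_{\mathcal W}=\sum_i C_i\|\eta_i\|_{C^j}<\infty.$$
Write $\Pi_\eta$ for the sum of the corresponding perturbations, and consider the equation
$$F_A^++\Pi_\eta(A)=0\tag{2.6}$$
for $L^2_j$ connections on the bundles $E_k$. We use the following results.

**Theorem 2.7** (Kronheimer [K2, Section 3]).

*(i) The map $(\eta,A)\mapsto\Pi_\eta(A)$ is smooth and gauge equivariant, takes values in $L^2_j$, and satisfies $|\Pi_\eta(A)|\le\|\eta\|_{\mathcal W}$. Modulo gauge, the linearization of (2.6) in $A$ is a compact perturbation of the usual Fredholm operator.*

*(ii) At an irreducible solution, the linearization of (2.6) in $(\eta,A)$ is surjective.*

*(iii) Suppose $\eta_n\to\eta$, and $A_n$ solves (2.6) for $\eta_n$ on $E$. Then either a subsequence converges modulo gauge, or (2.6) has a solution for $\eta$ on some $E_k$ with $k\ge1$.*

*Remark 2.8.* Kronheimer works with $U(N)$-connections of fixed determinant. For $N=2$, his perturbations are the ones above once the determinant holonomy is absorbed into the forms.

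No smallness of $\eta$ is needed in (iii). The pointwise bound on $F_A^+$ and (2.2) give convergence away from finitely many bubble points. Almost every loop in each family misses these points, so by dominated convergence the limit solves the same equation. Since $F_A^+$ does not concentrate, each bubble increases $p_1$. $\diamond$

### 2.3 Existence for large perturbations

The perturbations that we need are not small, so we give the argument which excludes reducibles.

**Proposition 2.9.** *Suppose $n(X,E)\ne0$. For every finite sum $\Pi$ of elementary perturbations and every $\epsilon>0$, there is a connection $A$ on $E$ with $|F_A^++\Pi(A)|\le\epsilon$ pointwise.*

*Proof.* Choose $\mathcal W$ so that it contains $\Pi$. As $X$ is simply connected and $w_2(E)\ne0$, every connection on $E_k$ has holonomy group $SO(3)$ or $SO(2)$. In the second case, $E_k$ is the sum of a trivial real line bundle and a complex line bundle $\Lambda$. The curvature and the imaginary parts of all holonomies are then multiples of one parallel section. Thus (2.6) becomes an equation for a connection on $\Lambda$, with values in real self-dual forms. Modulo gauge, its linearization is $d^+$ plus a compact operator, and has index $-b^+$.

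At such a solution, each $x\in X$ lies on a loop whose holonomy is not $\pm1$. By density, this holds for some $\gamma_i(\cdot,x)$. Varying $\eta_i$ produces all self-dual forms supported near $x$. The linearization of the abelian equation in $(\eta,A)$ therefore has dense image, and hence is surjective.

Apply the Sard–Smale theorem to these abelian equations and, using Theorem 2.7(ii), to the irreducible solutions on each $E_k$. We obtain a generic path in $\mathcal W$ from $0$ to a generic point $\eta$ within $\epsilon$ of $\Pi$. There are no reducible solutions along this path, since $1-b^+<0$. There are no irreducible solutions on $E_k$ for $k\ge1$, since $1-8k<0$. By Theorem 2.7(iii), the solutions on $E$ form a compact 1-manifold, which is oriented in the usual way. The signed count at $\eta$ is therefore $n(X,E)$. In particular a solution exists, and it satisfies the required inequality. $\square$

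## 3 The perturbation associated to a topological sphere

In this section we construct the form $P(A)$ from an injection $q$ as in Theorem 1.4. The construction depends on a small scale $\rho$. We write $s\lesssim t$ if $s\le Ct$ for a constant independent of $\rho$ and of the connection.

### 3.1 Smoothing

Let $D_r\subset\mathbb R^2$ be the closed disc of radius $r$. After rescaling, we may assume that $q$ is defined on $S^2\times D_4$. By invariance of domain, $U=q(S^2\times\operatorname{int}D_4)$ is open in $X$.

**Lemma 3.1.** *There is an orientation-preserving smooth immersion $\iota:U\to\mathbb R^4$.*

*Proof.* The sphere $q(S^2\times0)$ has square zero, so $w_2(X)$ vanishes on it. Since $U$ is oriented and homotopy equivalent to this sphere, it is parallelizable. An open parallelizable 4-manifold immerses in $\mathbb R^4$ by Hirsch's theorem [H]. $\square$

Near the compact set $q(S^2\times D_3)$, the immersion $\iota$ lets us form $x+v$ for small $v\in\mathbb R^4$, and the difference $x-x'\in\mathbb R^4$ of nearby points. There we measure distance and volume in the flat metric, which is uniformly comparable to the fixed metric on $X$. The latter is still used to define self-duality.

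For small $\rho>0$, put
$$R=C_1\,\omega_q(\rho),\qquad \delta=C_2\,D_q(\rho).$$
Both tend to zero with $\rho$. We choose constants $C_1,C_2\ge1$ so that, for $y,y'\in S^2\times D_3$,
$$d(y,y')\le\rho\ \Longrightarrow\ d(qy,qy')\le R,\tag{3.2}$$
$$d(qy,qy')\le4R\ \Longrightarrow\ d(y,y')\le\delta.\tag{3.3}$$
To arrange (3.3), cut the segment from $qy$ to $qy'$, which lies in $U$, into a bounded number of pieces of length at most $\omega_q(\rho)$ in the original metric. Note that $\delta\ge\rho$.

Let $N=S^2\times D_2$, with points written $y=(p,z)$. Average $\iota\circ q$ against a standard non-negative smooth kernel supported in balls of radius $\rho$, and call the result $\tilde f:N\to\mathbb R^4$. Define
$$f(y)=q(y)+\big(\tilde f(y)-\iota(q(y))\big).$$
Then $\iota\circ f=\tilde f$, so $f:N\to X$ is smooth. By (3.2),
$$d(f(y),q(y))\le R,\qquad |df|\lesssim L,\qquad\text{where } L=R/\rho.\tag{3.4}$$
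The map $f$ need not be injective or an immersion.

Choose a smooth function $\phi\ge0$ on $\mathbb R^4$ of integral one, supported in the open ball of radius $R$, with $\phi\lesssim R^{-4}$. Let $\Phi$ be the 4-form $\phi\,dv$. On the set of $(y,x)\in N\times X$ with $d(x,f(y))<4R$, define
$$v(y,x)=x-f(y)\in\mathbb R^4.$$
The function $\phi(v)$ and the closed form $v^*\Phi$ extend smoothly by zero to $N\times X$. Set
$$m(x)=\int_N\phi(v(y,x))\,dy.$$

**Lemma 3.5.** *If $\phi(v(y,x))$ and $\phi(v(y',x))$ are both non-zero, then $d(y,y')\le\delta$. Moreover,*
$$m\lesssim(\delta/R)^4,\qquad \|m\|\lesssim(\delta/R)^2.$$

*Proof.* Both $q(y)$ and $q(y')$ are within $2R$ of $x$, so the first claim follows from (3.3). The integrand defining $m(x)$ is therefore supported on a set of volume $\lesssim\delta^4$, which gives the pointwise bound. The $L^2$ bound follows because $\int_Xm\lesssim1$. $\square$

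### 3.2 The form $P(A)$

Let $\sigma\in\mathbb R/2\pi\mathbb Z$ act on $N$ by rotating $S^2$ about its poles. Whenever $v(y,x)$ is defined, we have a loop based at $x$:
$$\ell_{y,x}(\sigma)=f(\sigma\cdot y)+v(y,x).$$
The parameters $(y,v)$ range over a simply connected space. We may thus choose the holonomy of $\ell_{y,x}$ continuously, with value $1$ when $p$ is the north pole. Let
$$V(y,x)=\operatorname{Im}\operatorname{hol}_{\ell_{y,x}}(A)\in E_x,$$
so that $|V|\le1$. Fix a smooth function $\mu\ge0$ of integral one supported in $D_1$, independent of $\rho$.

**Definition 3.6.** For $z\in D_2$, restrict $V$ and $v^*\Phi$ to $S^2\times\{z\}\times X$ and integrate over the fibre $S^2$. This defines $E$-valued 2-forms on $X$:
$$P_z(A)=\int_{S^2}V\,v^*\Phi,\qquad P(A)=\int_{D_1}\mu(z)P_z(A)\,dz.\qquad\diamond$$

The part of $v^*\Phi$ with two legs along $S^2$ has size $\lesssim L^2\phi(v)$. Hence $|P(A)|\lesssim L^2m$, and Lemma 3.5 gives
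$$\|P(A)\|\lesssim(\delta/\rho)^2.\tag{3.7}$$

**Proposition 3.8.** *Suppose $n(X,E)\ne0$. For every $\alpha\in\mathbb R$ and every sufficiently small $\rho$, there is a smooth connection $A$ on $E$ with*
$$\|(F_A+\alpha P(A))^+\|<1.$$

*Proof.* In this proof $\rho$ and $\alpha$ are fixed, and the constants $C$ may depend on them. We can write
$$P(A)=\int_N\theta_y\otimes V(y,\cdot)\,dy,$$
where $\theta_y$ is a real 2-form which depends smoothly on $y$, is independent of $A$, and is supported within $R$ of $f(y)$. Partition $N$ into finitely many cells $N_i$ of diameter at most $\epsilon$. Choose $y_i\in N_i$ and put
$$\Pi(A)=\alpha\sum_i\Big(\int_{N_i}\theta_y\,dy\Big)^+\otimes V(y_i,\cdot).$$
For small $\epsilon$, each summand is an elementary perturbation on the ball of radius $3R$ about $f(y_i)$. Indeed, for each $\sigma$ the map $x\mapsto\ell_{y_i,x}(\sigma)$ is a translation. Also $|\Pi(A)|\le C$, independently of $\epsilon$ and $A$.

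Moving $y\in N_i$ to $y_i$, with $x$ fixed, moves each point of the loop $\ell_{y,x}$ along a path of length at most $C\epsilon$. Translations preserve volume. Thus (2.3) and Minkowski's inequality bound the $L^2$ norm of $V(y,\cdot)-V(y_i,\cdot)$ on the support of $\theta_y$ by $C\epsilon\|F_A\|$. Consequently
$$\|\Pi(A)-\alpha P(A)^+\|\le C\epsilon\|F_A\|.$$

Proposition 2.9 provides $A$ with $|F_A^++\Pi(A)|\le\epsilon$. By (2.2) we have $\|F_A\|\le C$, so $\|(F_A+\alpha P(A))^+\|\le C\epsilon$. Take $\epsilon$ small. As $F_A$ and $P(A)$ depend continuously on $A$, we may replace $A$ by a nearby smooth connection. $\square$

## 4 The vanishing theorem

We now study the analogues of the linear and quadratic terms in (1.3). The two propositions below hold for every smooth connection $A$ on $E$.

### 4.1 The linear term

**Proposition 4.1.** *For one of the two orientations of $S^2$, we have $\int_X\langle F_A\wedge P(A)\rangle=2$.*

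*Proof.* Let $f_{z,v}(p)=f(p,z)+v$. Changing variables from $(p,x)$ to $(p,v)$ gives
$$\int_X\langle F_A\wedge P_z(A)\rangle=\int_{\mathbb R^4}\phi(v)\Big(\int_{S^2}\langle f_{z,v}^*F_A,V\rangle\Big)dv.$$
Fix $z$ and $v$, and apply (2.4) to the images under $f_{z,v}$ of the circles of latitude. Up to a universal sign, the inner integral is the difference between the real parts of the holonomies at the two poles.

The holonomy at the north pole is $1$. The map $f_{z,v}$ is homotopic to $q(\cdot,0)$, so $w_2(E)$ is non-zero on it, and the holonomy at the south pole is $-1$. The inner integral therefore equals $2$ for the appropriate orientation. Finally, $\phi$ and $\mu$ have integral one. $\square$

We fix this orientation from now on.

### 4.2 The quadratic term

**Proposition 4.2.** *For all sufficiently small $\rho$,*
$$\Big|\int_X\langle P(A)\wedge P(A)\rangle\Big|\lesssim\delta\,(\delta/\rho)^6\,\|F_A\|.$$

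*Proof.* Define
$$J(z,z')=\int_X\langle P_z(A)\wedge P_{z'}(A)\rangle.$$
The quantity to be estimated is the integral of $\mu(z)\mu(z')J(z,z')$. By Lemma 3.5, $J(z,z')=0$ when $|z-z'|>\delta$. We bound the remaining values by sliding $z'$ away from $z$.

Let $e\in\mathbb R^2$ be a unit vector, assume $3\delta<1$, and fix $z,z'\in D_1$. Consider the 9-manifold
$$Y=S^2\times S^2\times[0,3\delta]\times X,$$
with coordinates $(p,p',u,x)$. On $Y$, write
$$y=(p,z),\qquad y'=(p',z'+ue),\qquad v=v(y,x),\qquad v'=v(y',x),$$
and set
$$\Omega=v^*\Phi\wedge v'^*\Phi,\qquad \psi=\langle V(y,x),V(y',x)\rangle.$$
The 8-form $\Omega$ is closed, and $\psi$ is a smooth function near its support. By Definition 3.6, the integral of $\psi\,\Omega$ over the slice with coordinate $u$ is $J(z,z'+ue)$. If $|z-z'|\le\delta$, this vanishes at $u=3\delta$. Stokes' theorem then gives
$$|J(z,z')|\le\int_Y|d\psi\wedge\Omega|.\tag{4.3}$$
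The same inequality holds trivially if $|z-z'|>\delta$.

To estimate the integrand, put
$$\Theta(y,x)=\int_0^{2\pi}|F_A|(\ell_{y,x}(\sigma))\,d\sigma,\qquad \Xi=\Theta(y,x)+\Theta(y',x).$$
By (3.4), the loops $\ell_{y,x}$ and $\ell_{y',x}$ have speed $\lesssim L$. If one of the five coordinates $(p,p',u)$ varies at unit speed, the points of these loops move at speed $\lesssim L$. If $x$ varies at unit speed, they move at unit speed.

The coefficient of $d\psi\wedge\Omega$ is $\phi(v)\phi(v')$ times the $9\times9$ determinant of $(d\psi,dv,dv')$. By (2.3) and $|V|\le1$, the entries of this matrix are bounded, up to constants, as follows.

| | five directions $(p,p',u)$ | four directions $x$ |
|---|---|---|
| one row $d\psi$ | $L^2\,\Xi$ | $L\,\Xi$ |
| eight rows $dv,\ dv'$ | $L$ | $1$ |

Take a factor $L$ out of each of the first five columns, and a factor $L\,\Xi$ out of the first row. The remaining entries are bounded, so
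$$|d\psi\wedge\Omega|\lesssim L^6\,\phi(v)\phi(v')\big(\Theta(y,x)+\Theta(y',x)\big).\tag{4.4}$$

Now integrate (4.3) against $\mu(z)\mu(z')$. For each $u$, the pair $(y,y')$ ranges over a subset of $N\times N$, and the right side of (4.4) is symmetric in $y$ and $y'$. The integral over $u$ contributes a factor $3\delta$. Therefore
$$\Big|\int_X\langle P(A)\wedge P(A)\rangle\Big|\lesssim\delta L^6\int_Xm(x)\int_N\phi(v(y,x))\,\Theta(y,x)\,dy\,dx.$$
Here $m\lesssim(\delta/R)^4$ by Lemma 3.5. Since the circle action preserves the measure on $N$, we also have
$$\int_X\int_N\phi(v(y,x))\,\Theta(y,x)\,dy\,dx=\int_0^{2\pi}\!\!\int_N\int_{\mathbb R^4}\phi(v)\,|F_A|(f(\sigma\cdot y)+v)\,dv\,dy\,d\sigma=2\pi\int_X m\,|F_A|.$$
By Cauchy–Schwarz and Lemma 3.5, this is $\lesssim(\delta/R)^2\|F_A\|$. Altogether we obtain the bound $\delta L^6(\delta/R)^6\|F_A\|$. Substituting $L=R/\rho$ completes the proof. $\square$

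### 4.3 Proof of the vanishing theorem

*Proof of Theorem 1.4.* Set
$$\alpha=1-\tfrac14\pi^2p_1(E),$$
which is independent of $\rho$. For small $\rho$, let $A$ be given by Proposition 3.8, and put $G=F_A+\alpha P(A)$. By (2.1) and Proposition 4.1,
$$1>\|G^+\|^2\ge\int_X\langle G\wedge G\rangle=\pi^2p_1(E)+4\alpha+\alpha^2\int_X\langle P(A)\wedge P(A)\rangle.$$
The first two terms on the right add up to $4$. Hence
$$\alpha^2\Big|\int_X\langle P(A)\wedge P(A)\rangle\Big|>3.\tag{4.5}$$

We also have $\|F_A^+\|\le1+|\alpha|\,\|P(A)\|$. From (2.2), (3.7) and $\delta\ge\rho$ it follows that $\|F_A\|\lesssim(\delta/\rho)^2$. Proposition 4.2 and (4.5) now give
$$1\lesssim\delta\,(\delta/\rho)^8.$$
Since $\delta=C_2D_q(\rho)$, this says that $D_q(\rho)\ge c\rho^{8/9}$. The last assertion follows because an $(a,b)$-Hölder map has $D_q(\rho)\lesssim\rho^{ab}$. $\square$

## 5 Applications

In this section we apply Theorem 1.4 to the $K3$ surface and its blow-up. Write
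$$X=K3\#\overline{\mathbb{CP}}^2,\qquad X'=3\mathbb{CP}^2\#20\overline{\mathbb{CP}}^2.$$
These manifolds have isomorphic intersection forms. They are therefore h-cobordant [W] and homeomorphic [Fr].

### 5.1 The $K3$ surface and its blow-up

Let $w\in H^2(K3;\mathbb Z)$ satisfy $w^2\equiv2\pmod4$. The $SO(3)$-bundle with $w_2\equiv w$ and $p_1=-6$ has a zero-dimensional moduli space, and its invariant is $\pm1$; see [DK, §9.1], [K1] and [KM3]. By the blow-up formula [FS], the same holds for the pulled-back bundle on $X$.

**Proposition 5.1.** *Let $q$ be a continuous injection of $S^2\times D^2$ into $K3$ or $X$ whose core sphere is non-zero in mod $2$ homology. Then $D_q(\rho)\ge c\rho^{8/9}$ for some $c>0$ and all small $\rho$.*

*Proof.* Write the class of the core as $s+ke$, where $s\in H_2(K3)$ and $e$ is the exceptional class. In the case of $K3$ we take $k=0$. This class has square zero, so $k^2=s^2$ is even. Thus $k$ is even, and $s\not\equiv0\pmod2$.

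By Theorem 1.4, it suffices to find $w$ with $w^2\equiv2\pmod4$ and $w\cdot s$ odd. Choose $u$ with $u\cdot s$ odd. If $u^2\equiv2\pmod4$, take $w=u$. Otherwise consider the quadratic form $t\mapsto t^2/2$ on $H_2(K3;\mathbb Z/2)$. It is non-degenerate of rank $22$, so it does not vanish identically on the orthogonal complement of $u$ and $s$, which has dimension at least $20$. Choose $t$ in this complement with $t^2\equiv2\pmod4$, and take $w=u+t$. $\square$

*Proof of Theorem 1.2.* We have $X'\cong(S^2\times S^2)\#2\mathbb{CP}^2\#19\overline{\mathbb{CP}}^2$. Let $S$ and $S^*$ be the two factor spheres of the first summand, which meet in one point. Let $j:S^2\times D^2\to X'$ be a smooth tubular neighborhood of $S$. The core of $q=h\circ j$ is non-zero mod $2$, since it has odd intersection number with $h(S^*)$. As $j$ is bi-Lipschitz, $D_q(\rho)\le CD_h(C\rho)$. The result follows from Proposition 5.1. $\square$

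### 5.2 Slice discs

Write $X_n(K)$ for the 4-manifold obtained by attaching an $n$-framed 2-handle to $B^4$ along $K$.

**Lemma 5.2.** *There are an untwisted Whitehead double $K$ and a smooth embedding of $X_0(K)$ in $X$ which is non-zero on second homology with $\mathbb Z/2$ coefficients.*

*Proof.* The $K3$ surface contains two disjoint copies of the nucleus [GM]. This is the handlebody given by a $0$-framed trefoil, with class $f$, and a $(-2)$-framed meridian, with class $s$. Since $f\cdot s=1$, the class $f$ is non-zero mod $2$.

The trefoil is a twisted Whitehead double of the unknot. Its $0$-trace, taken in the first nucleus, can therefore be drawn with three handles:

- a dotted circle;
- a $0$-framed Whitehead curve $H$, passing twice through the dotted circle and representing $f$;
- a meridian $G$ of the dotted circle, with framing $n\in\{\pm1\}$.

Now take the boundary sum of the second nucleus with a neighborhood of the exceptional sphere. In this handlebody the classes $e$ and $s+2f+e$ have squares $-1$ and $+1$, and each is represented by a 2-handle after handle slides. We thus find a knot $J$ and a copy of $X_{-n}(J)$ in $X$ which is disjoint from the first nucleus.

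Join this copy to the trefoil trace along an arc, and slide $G$ over its 2-handle. The resulting curve has knot type $J$ and framing $0$, and it still passes once through the dotted circle. Cancelling this pair leaves a 4-ball, in whose boundary $H$ is an untwisted Whitehead double $K$ of $J$. As $H$ passes algebraically zero times through the dotted circle, its framing and homology class are unchanged. $\square$

*Proof of Theorem 1.5.* Suppose the knot $K$ of Lemma 5.2 is $(a,b)$-Hölder slice. Place the given embedding of $D^2\times D^2$ in the 0-handle of $X_0(K)\subset X$. Its restriction to $\partial D^2\times D^2$ induces the zero framing, because parallel discs are disjoint. We may therefore join it to a smooth parametrization of the 2-handle. This gives an injection $q:S^2\times D^2\to X$ whose core is non-zero mod $2$.

The map $q$ is $(a,b)$-Hölder on each half. It is then $(a,b)$-Hölder globally, because the distance from a point of the 2-handle to the 0-handle is comparable to its distance from the attaching region. Proposition 5.1 gives $ab\le8/9$. $\square$

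### 5.3 Corks and exotic $\mathbb R^4$

*Proof of Theorem 1.6.* (i) By the cork theorem [CFHS, M], $X'$ is obtained from $X$ by removing a compact contractible submanifold $C$ and regluing it by a diffeomorphism of $\partial C$. This diffeomorphism extends to a homeomorphism of $C$ by [Fr]. An $(a,b)$-Hölder extension, combined with the identity outside $C$, would be an $(a,b)$-Hölder homeomorphism between $X$ and $X'$. Theorem 1.2 then gives $ab\le8/9$.

(ii) Since $X$ and $X'$ are h-cobordant, the Casson–Freedman construction ([DF]; see also [GS, §9.3]) gives an open set $\mathcal R\subset X'$ and a compact set $Z\subset\mathcal R$ with the following properties:

- $\mathcal R$ is homeomorphic to $\mathbb R^4$, and diffeomorphic to an open subset of $\mathbb R^4$;
- $X'\setminus Z$ embeds smoothly in $X$.

Let $g:\mathcal R\to\mathbb R^4$ be a homeomorphism which is $(a,b)$-Hölder on compact sets. Take $S$ and $S^*$ as in the proof of Theorem 1.2. Choose a small ball $B\subset\mathcal R$ and a closed tubular neighborhood $T$ of $S$ such that $B$ misses $T\cup S^*$. There is a compactly supported diffeomorphism $\lambda$ of $\mathbb R^4$ with $\lambda(g(B))\supset g(Z)$.

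Extend $g^{-1}\circ\lambda\circ g$ by the identity to a homeomorphism $\Psi$ of $X'$. It is $(ab,ab)$-Hölder, and $\Psi(T\cup S^*)$ misses $Z$. Composing with the embedding of $X'\setminus Z$ gives an $(ab,ab)$-Hölder injection of $T\cong S^2\times D^2$ into $X$. Its core has odd intersection number with the image of $S^*$. Proposition 5.1 now gives $(ab)^2\le8/9$. $\square$
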